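\documentclass[12pt,twoside]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\isoto}{\overset{\sim}{\rightarrow}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
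\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Semi-log canonical pairs are residues of normal pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to adjunction: every quasi-projective semi-log canonical pair is a Cartier
boundary divisor of a normal log canonical pair. Consequently, every semi-log canonical singularity
deforms to normal log canonical singularities, and it appears on a stable limit of normal varieties.
Whether it deforms to klt singularities is decided at the generic point of its minimal lc center.
In higher codimension, we characterize the unions of lc centers of normal pairs, and we show that
they include the weakly log canonical pairs with Galois conductor.
\end{abstract}

\maketitle


\section*{Introduction}

Our purpose is to determine which non-normal singularities come from normal ones.
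Semi-log canonical (slc) singularities arise from normal log canonical (lc) pairs in two ways:
on the limits of stable varieties~\cite{KSB88,Kol23}, and by adjunction to a boundary
divisor~\cite{Kol13}. Their definition, however, is a list of necessary conditions. It asks for Serre's
property $S_2$, nodes in codimension one, an invertible log pluricanonical sheaf, and an lc
normalization. Nothing in this list provides a deformation or an ambient space. We show that the conditions
are also sufficient.

The model is the pair $(\bA^n,\Sigma)$, where $\Sigma$ is the union of the coordinate hyperplanes,
together with its residue onto $\Sigma$. Ambro~\cite{Amb17} continued this residue to the deeper strata
of $\Sigma$, and was led to the larger class of weakly log canonical (wlc) singularities. He also
classified the toric face rings which are slc or wlc. These examples are built by glueing.
They need not be Cohen--Macaulay, and their construction gives no normal pair of which they are the residue.

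To see how such a pair may be found, consider the quotient $X$ of the surface $(xy=0)\subset \bA^3$
by the action $\frac1m(a,b,1)$, with $a,b$ prime to $m$. The smoothing $xy=t$ does not descend to a family
over the $t$-line unless $m\mid a+b$. But after the substitution $t=sz^N$, with $N\equiv a+b \bmod m$,
the threefold $xy=sz^N$ descends to a normal threefold in which $X$ is cut out by $s$.
Away from $z=0$ we have only multiplied the parameter by a unit, while along $z=0$ the deformation has become trivial
to high order. It turns out that this rescaling extends any deformation of a dense affine open subset across the
rest of the variety, whatever the singularities there. Moreover, it preserves the invertibility
of log pluricanonical sheaves. Since nodes can be smoothed, we obtain our main result (Theorem~\ref{main}):
\begin{quote}
{\em Every quasi-projective slc pair $(X,B)$ is a Cartier divisor in a normal variety $Y$, which
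carries an lc pair $(Y,X+\Delta)$ whose residue on $X$ is $(X,B)$. The two pairs have the same
indices, and $\Delta$ has the same coefficients as $B$.}
\end{quote}
Here the assertion on indices means that $Y$ can be chosen so that a given Cartier multiple of $K_X+B$
stays Cartier.

In particular, {\em every slc singularity has a $\Q$-Gorenstein deformation to normal lc singularities}
(Corollary~\ref{def}), and {\em it appears on a stable limit of normal varieties} (Theorem~\ref{ksba}).
So no smaller class of singularities can be used for the stable pair compactification of the moduli of normal
stable varieties. One may further ask which singularities are limits of klt singularities. This depends only on the
generic point of the minimal lc center (Theorem~\ref{klt}). For example, suppose $K_X$ is Cartier and
$X$ has normal crossings at that generic point. Then the singularity appears on a stable limit of canonical
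models of smooth varieties. Globally, every connected stable pair is a boundary divisor of a
normal stable pair, and every connected slc Calabi--Yau pair is an exceptional divisor over a normal lc
singularity (Theorem~\ref{proj}).

There is also a converse to adjunction in higher codimension. The unions of lc centers of normal lc pairs are
exactly the bases of slc log Calabi--Yau fibrations (Theorem~\ref{union}). A wlc pair whose conductor
is Galois, for example one with normal irreducible components, is an iterated residue of a normal
lc pair (Theorem~\ref{wlc}). Semiampleness descends from the normalization for such pairs.
Both statements fail for arbitrary projective wlc pairs (Example~\ref{cex}). We do not know
whether the first one holds for arbitrary wlc germs.

The closest earlier result is due to Koll\'ar~\cite{Kol11}. He embedded a projective local complete
intersection as a Cartier divisor with very negative normal bundle, by blowing up a general complete intersection
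which contains it, and he used this to construct lc singularities from normal crossings varieties.
Theorem~\ref{proj} follows his plan, without the complete intersection hypothesis.
For an arbitrary quasi-projective slc pair, Fujino~\cite{Fuj14} constructed a quasi-log structure, from a normal crossings
variety which dominates $X$ and whose boundary may have negative coefficients. For rational boundaries, the existence of
a quasi-log structure also follows from Theorem~\ref{main}, by adjunction~\cite{Amb03}.
Deformations of slc surface singularities were studied through their classification~\cite{KSB88}, and
Stevens~\cite{Ste98} showed that degenerate cusps are smoothable. In higher dimension, Tziolas~\cite{Tzi10}
gave smoothing criteria when the index one covers are complete intersections.
The rescaling itself is elementary. It is an affine modification in the sense of~\cite{KZ99}, and related uses of
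a high power of a function appear in Elkik's approximation theorem~\cite{Elk73} and in basic double
linkage~\cite{LR83}.

The paper is organized as follows. Section 1 fixes the terminology and recalls inversion of adjunction.
Section 2 contains the extension theorem and the main result. In Section 3 we apply them to
deformations, stable limits and projective pairs. Section 4 treats unions of lc centers and wlc pairs.


\section{Preliminary on slc pairs, thickenings}

We work over an algebraically closed field $k$ of characteristic zero. A {\em variety} is a reduced
quasi-projective $k$-scheme, possibly reducible or disconnected. Boundaries are effective, with rational coefficients.

\subsection{Pairs, lc centers}

Let $X$ be a variety of pure dimension $n\ge 1$ which is {\em demi-normal}, that is $S_2$ and at most nodal in
codimension one. Let $\pi\colon \bar X\to X$ be the normalization, with conductors $C\subset X$ and
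$\bar C\subset \bar X$. Let $B$ be an effective $\Q$-divisor with no component in $\Sing X$, and let $\bar B$ be its
transform on $\bar X$. If $rB$ is integral, denote by $\omega^{[r]}_{(X,B)}$ the $S_2$ sheaf
$\omega_X^{[r]}(rB)$. We call $(X,B)$ a {\em pair} if this sheaf is invertible for some $r\ge 1$, and we call
any such $r$ an {\em index}.

The pair is {\em slc} if $(\bar X,\bar C+\bar B)$ is lc. Its {\em lc centers} are the images of the
lc centers of $(\bar X,\bar C+\bar B)$. As in~\cite{Amb17}, we count the irreducible components of $X$ among them.
The components of $C$ are also lc centers. A normal lc pair has finitely many lc centers, and the
intersection of two of them is a union of lc centers (see~\cite{Amb03} and~\cite[Theorem 9.1]{Fuj11}).

\subsection{Thickenings}

\begin{defn}
A {\em thickening} of a pair $(X,B)$ is a pair $(Y,X+\Delta)$ with the following properties:
\begin{itemize}
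\item[a)] $Y$ is normal, and $X\subset Y$ is a Cartier divisor.
\item[b)] $\Delta$ is effective, and its support contains no generic point of $X$ or $C$.
\item[c)] $\Delta|_X=B$ on the smooth locus of $X$.
\end{itemize}
\end{defn}

By a), $Y$ is smooth at the smooth points of $X$, so c) makes sense.
We may always replace $Y$ by an open neighborhood of $X$.

\begin{lem}\label{adj}
Let $(Y,X+\Delta)$ be a thickening of $(X,B)$, with index $r$.
\begin{itemize}
\item[1)] The residue is an isomorphism
$\Res^{[r]}\colon \omega^{[r]}_{(Y,X+\Delta)}|_X\isoto \omega^{[r]}_{(X,B)}$.
\item[2)] $(X,B)$ is slc if and only if $(Y,X+\Delta)$ is lc near $X$.
\item[3)] In this case, the lc centers of $(X,B)$ are the lc centers of $(Y,X+\Delta)$ which are contained in $X$.
\end{itemize}
\end{lem}

\begin{proof}
At the points of codimension at most one in $X$, the variety $Y$ is Gorenstein and $r\Delta$ is Cartier.
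So 1) holds at these points. It then holds everywhere, since both sheaves are $S_2$.
In particular, the different of $\Delta$ on $\bar X$ is $\bar C+\bar B$, and 2) is Kawakita's inversion
of adjunction~\cite{Kwk07}. For 3), we use~\cite[Corollary 11]{Kol11s}: under $\bar X\to Y$,
the image of an lc center is an lc center, and the preimage of an lc center is a union of lc centers.
\end{proof}

\begin{lem}\label{lci}
Let $S$ be a finite set of points of $X$, not necessarily closed, at which $X$ is a local complete intersection.
Then some open neighborhood $U$ of $S$ is a Cartier divisor in a normal Gorenstein variety $V$,
such that $V\setminus U$ is smooth.
\end{lem}

\begin{proof}
Embed $X$ as a closed subvariety of codimension $c\ge 1$ in an open subset $P$ of a projective space.
Over a semi-local ring, a locally free module of constant rank is free. So after shrinking $P$ around $S$,
we may suppose that $U=X\cap P$ is the fiber over $0$ of a flat morphism $F\colon P\to \bA^c$. By generic
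smoothness, there is a line $\ell$ through $0$ over whose general point $F$ is smooth.
Let $V$ be obtained from $F^{-1}(\ell)$ by removing the singular fibers other than $U$.
It is a local complete intersection, smooth outside $\Sing U$, hence normal.
\end{proof}


\section{Extension of thickenings}

\subsection{Rescaling the parameter}

Let $\bA^m\subset \bP^m$ be the open subset $(x_0\ne 0)$. For $N\ge 1$, let
$\rho\colon \bT_N\to \bP^m$ be the total space of the line bundle $\cO(-N)$. The tautological section $s$
of $\rho^*\cO(-N)$ cuts out the zero section, which we identify with $\bP^m$. The product $sx_0^N$ is a regular
function on $\bT_N$, and it identifies $\rho^{-1}(\bA^m)$ with $\bA^m\times \bA^1$.

Let $D\subset \bA^m$ be a closed subscheme, and $t$ a regular function on $D$. Embed $D$ in $\rho^{-1}(\bA^m)$
as the graph
$$
sx_0^N=t,
$$
and let $D_N\subset \bT_N$ be its scheme-theoretic closure. Let $D_0\subset \bP^m$ be the scheme-theoretic
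closure of $D\cap (t=0)$.

\begin{lem}\label{res}
The following hold for all $N\gg 0$:
\begin{itemize}
\item[1)] $D_N\cap (s=0)=D_0$, as schemes.
\item[2)] $D_N\cap (x_0=0)\subseteq \rho^{-1}(D_0)$.
\end{itemize}
\end{lem}

\begin{proof}
Choose finitely many forms which generate the homogeneous ideal of $D_0$. Let $F$ be one of them, of degree $e$.
The function $F/x_0^e$ is divisible by $t$ on $D$. Hence $F/x_0^e=t\cdot P/x_0^a$ on $D$, for some form $P$
of degree $a$. If $N>a-e$, then
$$
F=s\,x_0^{N+e-a}P
$$
is an identity between regular sections of $\rho^*\cO(e)$. It holds on the graph, hence on $D_N$.
Therefore $F$ vanishes on $D_N\cap (s=0)$ and on $D_N\cap (x_0=0)$. This gives 2), and one inclusion in 1).
For the other inclusion, the closed subscheme $D_N\cap (s=0)$ of $\bP^m$ contains $D\cap (t=0)$, hence it contains $D_0$.
\end{proof}

\subsection{Extension of the log structure}

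\begin{thm}\label{ext}
Let $(X,B)$ be a pair with index $r$, and $L$ an ample line bundle on $X$. Let $S\subset X$ be a finite set
which contains the generic points of $X$ and $C$. Let $U$ be an open neighborhood of $S$, and
$(V,U+\Delta_V)$ a thickening of $(U,B|_U)$ with index $r$.

Then $(X,B)$ has a thickening $(Y,X+\Delta)$ with index $r$, which coincides with $(V,U+\Delta_V)$ near $S$.
Moreover, $\cO_Y(-X)|_X\simeq L^{e}$, where $e$ may be taken arbitrarily large.
\end{thm}

\begin{proof}
{\em Step 1: coordinates.} Embed $X$ in a projective space by a power of $L$, and let $X^c$ be its
closure. For a form $f$, denote by $X^c_f$ the open subset where $f\ne 0$.
After shrinking $V$ around $S$, we may suppose that $V$ is affine and that $U$ is cut out by a function $t$.

Choose a form $f_1$ of positive degree with $S\subset X^c_{f_1}\subseteq U$. Choose a function $h$ on $V$ which vanishes on
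$U\setminus X^c_{f_1}$, and at no point of $S$. On $X^c_{f_1}$ we can write $h=f_2/f_1^a$ for some form $f_2$.
Then $U\cap (h\ne 0)=X^c_{f_1f_2}$. Replace $V$ by $V\cap (h\neq 0)$, and compose with a Veronese embedding in which
$f_1f_2$ becomes the coordinate $x_0$. We now have
$$
X^c\subset \bP^m,\qquad U=X^c\cap \bA^m,
$$
and $U$ is dense in $X^c$.

Lift the coordinate functions of $\bA^m$ from $U$ to $V$, and complete the lifts to a set of generators of the algebra
$\cO(V)$. After subtracting polynomials in the lifts, the additional generators vanish on $U$.
So after increasing $m$, we may suppose that $U\subset \bA^m$ extends to a closed embedding $V\subset \bA^m$.

{\em Step 2: choice of $N$.} Choose finitely many forms $g_\alpha$ such that the sets $X_\alpha=X^c_{g_\alpha}$ are
contained in $X$ and cover it, and such that $\omega^{[r]}_{(X,B)}$ has a generator $\sigma_\alpha$ on $X_\alpha$.
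The open set $V_\alpha=V\cap (g_\alpha\ne 0)$ is affine. By Lemma~\ref{adj}.1), there exists
$$
\tilde\sigma_\alpha\in \Gamma(V_\alpha,\omega^{[r]}_{(V,U+\Delta_V)})\quad \text{with}\quad
\Res^{[r]}\tilde\sigma_\alpha=\sigma_\alpha|_{U\cap X_\alpha}.
$$
Let $D^\alpha\subset V$ be the union of $V\setminus V_\alpha$ and the zero locus of $\tilde\sigma_\alpha$.
It is closed in $V$, and $g_\alpha$ vanishes at every point of $D^\alpha\cap U$.

Now take $N$ so large that Lemma~\ref{res} holds for the function $t$ and each of the finitely many closed subsets
$V$, $\Supp \Delta_V$ and $D^\alpha$ of $\bA^m$. In particular,
\begin{equation}\label{sep}
(D^\alpha)_N\cap X_\alpha=\emptyset.
\end{equation}
Set $Y=V_N\setminus \rho^{-1}(X^c\setminus X)$. It is a variety of pure dimension $n+1$, which contains $V$ as the
dense open subset $(x_0\ne 0)$. The section $s$ vanishes on no component of $Y$, and its zero scheme is $X$, by
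Lemma~\ref{res}.1). Thus $X$ is a Cartier divisor in $Y$, and $\cO_Y(-X)|_X=\cO_X(N)$.

{\em Step 3: $Y$ is normal near $X$.} A point of codimension at most one in $X$ either belongs to $U$, or is a smooth
point of $X$. In both cases $Y$ is normal there. Let $\nu\colon Y^\nu\to Y$ be the normalization.
The Cartier divisor $X'=\nu^{-1}(X)$ has pure dimension $n$ and no embedded points. The morphism $X'\to X$ is finite,
and it is an isomorphism outside a subset of codimension two. Since $X$ is $S_2$, it is an isomorphism.
By Nakayama's lemma, $\nu_*\cO_{Y^\nu}/\cO_Y$ is zero near $X$. We replace $Y$ by its normal locus.

{\em Step 4: the boundary.} Let $G_j$ be the irreducible components of $X\setminus U=X\cap (x_0=0)$. They are prime
divisors on $X$, and $X$ is smooth at their generic points, by the assumption on $S$.
The divisor $Y\cap (x_0=0)$ has pure dimension $n$, and it contains each $G_j$. By Lemma~\ref{res}.2), it is contained in
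the union of the irreducible $n$-dimensional varieties $\rho^{-1}(G_j)$. Therefore its components are exactly
$$
E_j=Y\cap \rho^{-1}(G_j),
$$
and $E_j$ is open in $\rho^{-1}(G_j)$. In particular, $E_j\cap X=G_j$ as schemes. Define
$$
\Delta=\overline{\Delta_V}+\sum_j \mult_{G_j}(B)\, E_j,
$$
where $\overline{\Delta_V}$ is the closure of $\Delta_V$ in $Y$. By Lemma~\ref{res}.1), the support of
$\overline{\Delta_V}$ meets $X$ in the closure of $U\cap \Supp\Delta_V$. So it contains no $G_j$.
It follows that $\Delta|_X=B$ on the smooth locus of $X$.

{\em Step 5: the index.} By~\eqref{sep}, the open set $Y_\alpha=Y\cap (g_\alpha\ne 0)\setminus (D^\alpha)_N$
contains $X_\alpha$. The form $\tilde\sigma_\alpha$ generates $\omega^{[r]}_{(Y,X+\Delta)}$ on $Y_\alpha\cap V$.
So its divisor, as a rational pluri-differential form on $Y_\alpha$, satisfies
$$
(\tilde\sigma_\alpha)+r(X+\Delta)=\sum_j c_jE_j|_{Y_\alpha}
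$$
for some integers $c_j$. Suppose $E_j$ meets $Y_\alpha$. Then $g_\alpha$ does not vanish on $G_j$, so the generic point
$\gamma$ of $G_j$ belongs to $X_\alpha$. Both $X$ and $Y$ are smooth at $\gamma$. Near $\gamma$ we can write
$\tilde\sigma_\alpha=z^{c_j}\tau$, where $z$ is an equation of $E_j$ and $\tau$ generates $\omega^{[r]}_{(Y,X+\Delta)}$.
Taking residues, we get
$$
\sigma_\alpha=(z|_X)^{c_j}\Res^{[r]}\tau .
$$
Here $z|_X$ is a local parameter at $\gamma$, while $\sigma_\alpha$ and $\Res^{[r]}\tau$ both generate
$\omega^{[r]}_{(X,B)}$ at $\gamma$. Hence $c_j=0$.

Since $Y$ is normal, $\tilde\sigma_\alpha$ generates $\omega^{[r]}_{(Y,X+\Delta)}$ on all of $Y_\alpha$.
We conclude by replacing $Y$ with $\cup_\alpha Y_\alpha$.
\end{proof}

\subsection{The converse of adjunction}

\begin{thm}\label{main}
Let $(X,B=\sum_j b_jB_j)$ be an slc pair with index $r$. There exist a normal variety $Y$ which contains $X$ as a
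Cartier divisor, and prime divisors $E_j\subset Y$ with $E_j\cap X=B_j$, such that $\Delta=\sum_j b_jE_j$
has the following properties:
\begin{itemize}
\item[1)] $(Y,X+\Delta)$ is an lc pair with index $r$.
\item[2)] The residue is an isomorphism
$
\Res^{[r]}\colon \omega^{[r]}_{(Y,X+\Delta)}|_X\isoto \omega^{[r]}_{(X,B)}.
$
\item[3)] The lc centers of $(X,B)$ are the lc centers of $(Y,X+\Delta)$ which are contained in $X$.
\end{itemize}
\end{thm}

\begin{proof}
Let $S$ be the set of generic points of $X$ and $C$. These points are smooth or nodal, and they lie outside $\Supp B$.
By Lemma~\ref{lci}, some neighborhood $U\subseteq X\setminus \Supp B$ of $S$ has a Gorenstein thickening with $\Delta_V=0$.
Extend it by Theorem~\ref{ext}. The divisors $B_j$ are among the $G_j$ of Step 4, so $\Delta$ has the stated form.
After shrinking $Y$, properties 1)--3) follow from Lemma~\ref{adj}.
\end{proof}

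\begin{rem}
In general, the normal bundle of $X$ cannot be chosen trivial. Let $X$ be the union of two smooth projective surfaces
$X_1,X_2$ which meet transversally along a smooth curve $C$. Along $C$, a thickening has formal equations $xy=t^jh$, with $j\ge 1$
and $h|_C\ne 0$. The functions $h|_C$ define a non-zero section of $N_{C/X_1}\otimes N_{C/X_2}\otimes \cO_C(-jX)$.
If $C$ has negative self-intersection on both surfaces, it follows that $X\cdot C<0$.
For this reason, the deformations of the next section are local on $X$.
\end{rem}


\section{Limits of normal singularities}

\subsection{Deformations}

\begin{cor}\label{def}
Let $x$ be a closed point of an slc pair $(X,B)$ with index $r$. After shrinking $X$ around $x$, there exist a normal pair
$(Y,\Delta)$ with index $r$ and a flat morphism $t\colon Y\to \bA^1$, whose fiber over $0$ is $(X,B)$, and whose other
non-empty fibers are normal lc pairs. If $B=0$, then $\Delta=0$.
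\end{cor}

\begin{proof}
Take $(Y,X+\Delta)$ as in Theorem~\ref{main}, and shrink $Y$ around $x$ so that $X$ has an equation $t$.
By Bertini's theorem, all but finitely many fibers of $t$ are normal lc pairs. Remove the exceptions other than $X$.
\end{proof}

We say that an slc pair $(X,B)$ is a {\em limit of klt pairs} at a point $\xi\in X$, not necessarily closed,
if some neighborhood $U$ of $\xi$ has a thickening $(V,U+\Delta_V)$ such that $(V,\Delta_V)$ is klt outside $U$.
Then $(V,\Delta_V)$ is klt everywhere, since $U$ is Cartier and $(V,U+\Delta_V)$ is lc near $U$.

\begin{exmp}
Let $X$ be the spectrum of the Stanley--Reisner ring of a connected triangulated closed surface.
It is slc, by~\cite[Section 4]{Amb17}. So it deforms to normal lc threefolds near its vertex.
If the surface is a torus, then $X$ is not Cohen--Macaulay, by Reisner's criterion. Since klt singularities are Cohen--Macaulay,
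$X$ is not a limit of klt pairs at the vertex. Thus lc cannot be improved to klt in Corollary~\ref{def}.
\end{exmp}

By Theorem~\ref{main}.3), there is a unique minimal lc center through each point of an slc pair.

\begin{thm}\label{klt}
Let $x$ be a closed point of an slc pair $(X,B)$, and let $W$ be the minimal lc center through $x$. The following are equivalent:
\begin{itemize}
\item[a)] $(X,B)$ is a limit of klt pairs at $x$.
\item[b)] $(X,B)$ is a limit of klt pairs at the generic point of $W$.
\end{itemize}
\end{thm}

\begin{proof}
$a)\Longrightarrow b)$ Every neighborhood of $x$ contains the generic point $w$ of $W$.

$b)\Longrightarrow a)$ After shrinking $X$, every lc center passes through $x$, hence it contains $W$.
Let $(V,U+\Delta_V)$ be a thickening as in b), with $w\in U$. Then $U$ contains the set $S$ of generic points of
all lc centers, including those of $X$ and $C$. Let $r$ be a common index of $(X,B)$ and of this thickening.
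By Theorem~\ref{ext} and Lemma~\ref{adj}, there is an lc thickening $(Y,X+\Delta)$ with index $r$ which coincides with the given
one near $S$.

Suppose $Z$ is an lc center of $(Y,X+\Delta)$, of positive codimension, with $x\in Z\not\subseteq X$.
The intersection $Z\cap X$ is a union of lc centers of $(Y,X+\Delta)$. By Lemma~\ref{adj}.3), they are lc centers of $(X,B)$.
Therefore $w\in Z$. But near $w$, the pair $(Y,X+\Delta)$ is klt outside $X$. This is a contradiction.
Hence $(Y,\Delta)$ is klt outside $X$, in a neighborhood of $x$.
\end{proof}

\begin{cor}\label{can}
Suppose $W\not\subseteq \Supp B$, and $X$ is a local complete intersection at the generic point of $W$.
Then $(X,B)$ is a limit of klt pairs at $x$. If moreover $B=0$ and $K_X$ is Cartier, then a neighborhood of $x$
has a thickening with $\Delta=0$, such that $K_Y$ is Cartier and $Y$ has canonical singularities.
\end{cor}

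\begin{proof}
Lemma~\ref{lci} gives b), with $\Delta_V=0$ and $V$ Gorenstein. In the second case, we may take $r=1$ in the proof
above, and $\Delta=0$. A klt variety with Cartier canonical divisor is canonical.
\end{proof}

\subsection{Stable limits}

To compactify our deformations, we use the following result of Hacon and Xu~\cite[Theorem 1.1]{HX13}.
Let $(W,\Gamma)$ be a dlt pair, projective over a normal variety $T$, and let $T^0\subseteq T$ be an open subset
which meets the image of every stratum of $\lfloor\Gamma\rfloor$. If $(W,\Gamma)$ has a good minimal model over $T^0$,
then it has one over $T$. The next lemma is their construction of lc closures, in the form that we need.

\begin{lem}\label{clo}
Let $T$ be a normal irreducible variety, and $T^0\subseteq T$ a dense open subset. Let $(Y,\Theta)$ be a normal lc pair, projective and
birational over $T^0$, with $K_Y+\Theta$ ample over $T^0$. Let $W\to T$ be a projective resolution whose restriction
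$W^0\to T^0$ factors through $Y$. Let $K_{W^0}+\Gamma^0$ be the pullback of $K_Y+\Theta$, and let $\Gamma$ be the
closure of the positive part of $\Gamma^0$. Let $F\ge 0$ be a Cartier divisor on $T$. Suppose that its pullback $F_W$ is
reduced and has no common component with $\Gamma$, and that $\Gamma+F_W$ has simple normal crossings support.

Then $Y\to T^0$ extends to a projective morphism $Y^c\to T$ such that $(Y^c,\Theta^c+F_{Y^c})$ is a normal lc pair and
$K_{Y^c}+\Theta^c$ is ample over $T$, where $\Theta^c$ is the closure of $\Theta$.
If $(Y,\Theta)$ is klt, so is $(Y^c,\Theta^c)$. If $\Theta=0$ and $Y$ is canonical, so is $Y^c$.
\end{lem}

\begin{proof}
If a stratum of $\lfloor \Gamma\rfloor$ is disjoint from $W^0$, blow it up and replace $\Gamma$ by its strict transform.
This preserves the hypotheses, and it decreases the number of strata. So we may suppose that every stratum meets $W^0$.

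On $W^0$, the divisor $K_W+\Gamma$ is the sum of the pullback of $K_Y+\Theta$ and an effective divisor which is exceptional over $Y$.
Therefore $(W,\Gamma)$ has a good minimal model over $T^0$, and its lc model over $T^0$ is $(Y,\Theta)$.
By the result quoted above, $(W,\Gamma)$ has an lc model $(Y^c,\Theta^c)$ over $T$. Every component of $\Gamma$ meets $W^0$,
so $\Theta^c$ is the closure of $\Theta$. Since $F_W$ comes from $T$, the pair $(Y^c,\Theta^c+F_{Y^c})$ is the
lc model of the lc pair $(W,\Gamma+F_W)$. In the last two cases of the statement, we have $\lfloor\Gamma\rfloor=0$
and $\Gamma=0$, respectively.
\end{proof}

By a {\em stable family} we mean here a normal pair $(\cX,\cB)$, flat and projective with connected fibers over a smooth
curve $A$, such that $K_\cX+\cB$ is ample over $A$ and $(\cX,\cB+\cX_a)$ is lc for every $a\in A$.
Its fibers are stable slc pairs~\cite[Chapter 2]{Kol23}, and its general fiber is normal.

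\begin{thm}\label{ksba}
Let $x$ be a closed point of an slc pair $(X,B)$. There exist a stable family $(\cX,\cB)\to A$ with normal general fiber,
and a point on a fiber $(\cX_a,\cB_a)$, at which this fiber is \'etale locally isomorphic to $(X,B)$ at $x$.
In each of the following cases, the family can be chosen with an additional property.
\begin{itemize}
\item[1)] If $B=0$, then $\cB=0$.
\item[2)] If $(X,B)$ is a limit of klt pairs at $x$, then the general fiber is klt.
\item[3)] If $B=0$, $K_X$ is Cartier, and $X$ is a local complete intersection at the generic point of the minimal lc center
through $x$, then $\cB=0$ and the general fiber is the canonical model of a smooth variety of general type.
\end{itemize}
\end{thm}

\begin{proof}
Take an lc thickening $(Y,X+\Delta)$ near $x$, with $Y$ irreducible and $X$ cut out by $t\colon Y\to \bA^1$.
We use Theorem~\ref{main} in general and in case 1), a thickening with $(Y,\Delta)$ klt in case 2), and
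Corollary~\ref{can} in case 3). Choose a normal compactification of $Y$ which is projective over $\bA^1$.

Apply semistable reduction~\cite[Theorem 7.17]{KM98}. We obtain a base change $(A,a)\to (\bA^1,0)$ such that the
normalized pullback $T$ of the compactification has a projective resolution $W$ with reduced fiber $W_a$.
Moreover, $W_a$, the exceptional locus and the transform of $\Delta$ together have simple normal crossings.
We shrink $A$ around $a$ whenever necessary, and we keep only the component of $T$ through $x$.
The base change $(Y',\Delta')$ of $(Y,\Delta)$ is normal, its fiber over $a$ is $(X,B)$, and $(Y',X+\Delta')$ is
lc~\cite[Lemma 7.6]{KM98}. The pair $(Y',\Delta')$ is klt in case 2). In case 3), $Y'$ is klt with $K_{Y'}$ Cartier, hence canonical.

Since $W_a$ is reduced and $(Y',X+\Delta')$ is lc, no component of $W_a$ has positive coefficient in the
log pullback of $(Y',\Delta')$. So Lemma~\ref{clo} applies to $(Y',\Delta')$, with $T^0=Y'$ and $F=T_a$.
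We obtain a pair $(Y^c,\Delta^c)$, projective over $A$, which contains $(Y',\Delta')$ as an open subset, and such that
$(Y^c,\Delta^c+Y^c_a)$ is lc.

Choose a very ample divisor $M$ on $Y^c$ such that $K_{Y^c}+\Delta^c+M$ is ample over $A$. Let $H\sim 2M$ be a general
hypersurface section, so that $x\notin H$. Let $\cX\to Y^c$ be the double cover branched along $H$, and let $\cB$ be the pullback
of $\Delta^c$. Then $K_\cX+\cB$ is the pullback of $K_{Y^c}+\Delta^c+\frac12H$. Hence it is ample over $A$, and
$(\cX,\cB+\cX_a)$ is lc. The cover is \'etale over $x$. Since $H$ is general, the cover preserves klt and canonical singularities.
Finally, shrink $A$ and replace it by the Stein factorization of $\cX\to A$, which is \'etale over $a$ because $\cX_a$ is reduced.
\end{proof}

\subsection{The projective case}

\begin{thm}\label{proj}
Let $(X,B)$ be a connected projective slc pair with index $r$.
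\begin{itemize}
\item[1)] There exist an lc thickening $(Y,X+\Delta)$ with index $r$, a normal affine variety $Z$, and a projective birational morphism
$\mu\colon Y\to Z$ which contracts $X$ to a point $0$ and induces an isomorphism $Y\setminus X\isoto Z\setminus \{0\}$.
\item[2)] If $\omega^{[r]}_{(X,B)}\simeq \cO_X$, we can arrange that $(Z,\mu_*\Delta)$ is an lc pair with index $r$, and
$K_Y+X+\Delta=\mu^*(K_Z+\mu_*\Delta)$.
\item[3)] If $K_X+B$ is ample, then $(X,B)$ has an lc thickening $(Y^c,X+\Delta')$ such that $Y^c$ is irreducible and projective,
and $K_{Y^c}+X+\Delta'$ is ample.
\end{itemize}
\end{thm}

\begin{proof}
1) The variety $Y$ of Theorem~\ref{main} is a neighborhood of $X$ in the closed subvariety $V_N\subset \bT_N$.
The contraction of the zero section of $\bT_N$ is a projective morphism to an affine cone, and it is an isomorphism elsewhere.
Pull it back to the component of the normalization of $V_N$ which contains $X$, and let $Z$ be the Stein factorization.
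Then $X$ is the only fiber of positive dimension. After shrinking $Z$ around $0$, the preimage of $Z$ is contained in $Y$.

2) Write $\cO_Y(-X)|_X=L^e$, with $L$ ample. By Serre vanishing, we may take $e$ so large that $H^1(X,L^{ej})=0$ for all $j\ge 1$.
The line bundle $\cM=\omega^{[r]}_{(Y,X+\Delta)}$ is trivial on $X$. A trivializing section lifts successively to all
infinitesimal neighborhoods of $X$. By the theorem on formal functions, it lifts to a section of $\cM$ over a neighborhood of
$0\in Z$. After shrinking $Z$, this section generates $\cM$. Since $X$ is exceptional, the same form generates
$\omega^{[r]}_{(Z,\mu_*\Delta)}$. The claim follows.

3) After shrinking $Z$, the divisor $K_Y+X+\Delta$ is ample over $Z$. Apply Lemma~\ref{clo} with $T^0=Z$,
with $T$ a normal projective closure of $Z$, and with $\Theta=X+\Delta$ and $F=0$.
Let $\Delta'$ be the sum of the closure of $\Delta$ and the pullback of a general, sufficiently ample divisor on $T$.
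The latter divisor does not pass through $0$.
\end{proof}


\section{Unions of lc centers of higher codimension}

\subsection{The criterion}

The implication $a)\Longrightarrow b)$ below is the adjunction of~\cite{Amb03}, carried out on a dlt model.
For the converse, we combine Theorem~\ref{main} with the usual cone construction (cf.~\cite[Section 3.1]{Kol13}).

\begin{thm}\label{union}
Let $X$ be a variety, not necessarily equidimensional, and let $\Lambda\in \Pic(X)\otimes \Q$. The following are equivalent:
\begin{itemize}
\item[a)] $X$ is a union of lc centers of a normal lc pair $(Y,\Theta)$, with $(K_Y+\Theta)|_X\sim_\Q \Lambda$.
\item[b)] There exist an slc pair $(X',B')$ and a projective morphism $f\colon X'\to X$, with $f_*\cO_{X'}=\cO_X$ and
$K_{X'}+B'\sim_\Q f^*\Lambda$.
\end{itemize}
\end{thm}

\begin{proof}
$a)\Longrightarrow b)$ After taking the product with $(\bA^1,\{0\})$, we may suppose that $X$ has positive codimension in $Y$.
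Choose a log resolution on which the preimage of $X$ is a divisor, having simple normal crossings with the exceptional locus
and the transform of $\Theta$. By running a minimal model program over $Y$, we obtain a $\Q$-factorial crepant dlt model
$\mu\colon (Y',\Theta')\to (Y,\Theta)$~\cite[Theorem 1.34]{Kol13}. It coincides with the resolution at the generic point
of each of its lc centers.

Let $X'$ be the union of the components of $\lfloor\Theta'\rfloor$ which are mapped into $X$.
By the choice of the resolution, $X'$ contains every lc center of $(Y',\Theta')$ which is mapped into $X$.
Hence $\mu(X')=X$, and no lc center of $(Y',\Theta'-X')$ is mapped into $X$.
Since $Y'$ is $\Q$-factorial and $(Y',\Theta')$ is dlt, adjunction gives an slc pair $(X',B')$ with
$K_{X'}+B'\sim_\Q (\mu|_{X'})^*\Lambda$ (see~\cite[Corollary 5.25]{KM98} and~\cite[Chapter 4]{Kol13}).

Over $Y$, we have $-X'\sim_\Q K_{Y'}+\Theta'-X'$. By the torsion-free theorem~\cite[Theorem 1.12]{Fuj14}, each associated point
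of $R^1\mu_*\cO_{Y'}(-X')$ is the generic point of the image of an lc center of $(Y',\Theta'-X')$. So none of them belongs to $X$.
Therefore the connecting map $\mu_*\cO_{X'}\to R^1\mu_*\cO_{Y'}(-X')$ is zero. Then $\cO_Y\to \mu_*\cO_{X'}$ is surjective,
that is $\mu_*\cO_{X'}=\cO_X$.

$b)\Longrightarrow a)$ Replace $(X',B')$ by its product with $(\bP^1,\{0\}+\{\infty\})$. Then $\dim X<\dim X'$, and an ample line
bundle $M$ on $X'$ satisfies $f_*M^j=0$ for $j<0$. Consider the projective morphism
$$
c\colon T=\Spec_{X'}\bigoplus_{j\ge 0}M^j\to Z=\Spec_X\bigoplus_{j\ge 0}f_*M^j .
$$
It maps the zero section $X'\subset T$ onto the vertex $X\subset Z$, and it is an isomorphism elsewhere.
The vertex has codimension at least two. Since $f_*M^j=0$ for $j<0$, the sheaf $\cO_Z$ is the direct image of
$\cO_{Z\setminus X}$. Hence $Z$ is demi-normal.

Let $B_T$ be the pullback of $B'$, and let $B_Z$ be its image in $Z$. Choose an index $r$ such that
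$\omega^{[r]}_{(X',B')}\simeq f^*\cL$, where $\cL$ is a line bundle of class $r\Lambda$.
The pair $(T,X'+B_T)$ is slc, and $\omega^{[r]}_{(T,X'+B_T)}$ is the pullback of $\cL$.
Restrict this isomorphism to $Z\setminus X$, and extend it across $X$ by the $S_2$ property. We see that $\omega^{[r]}_{(Z,B_Z)}$ is also
the pullback of $\cL$, and that $c$ is crepant. Thus $(Z,B_Z)$ is slc, $X=c(X')$ is a union of its lc centers,
and $\omega^{[r]}_{(Z,B_Z)}|_X\simeq \cL$. Now apply Theorem~\ref{main} to $(Z,B_Z)$.
\end{proof}

\subsection{Weakly log canonical pairs}

We recall the definitions of~\cite[Section 3]{Amb17}. Let $X$ be weakly normal, $S_2$ and of pure dimension, with normalization
$\pi\colon \bar X\to X$ and conductors $C,\bar C$. Let $g\colon \bar C^n\to C^n$ be the induced finite morphism between
the normalized conductors. Let $B$ be an effective $\Q$-divisor with no component in $\Sing X$.
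For even $r$ with $rB$ integral, the sheaf $\omega^{[r]}_{(X,B)}$ consists of the sections $\omega$ of
$\pi_*\omega^{[r]}_{(\bar X,\bar C+\bar B)}$ such that
$$
\Res^{[r]}_{\bar C^n}\omega=g^*\eta
$$
for some rational pluri-differential form $\eta$ on $C^n$. For $r=0$, this sheaf is $\cO_X$. If $X$ is demi-normal, it is the sheaf of
Section 1, by~\cite[Proposition 5.8]{Kol13}. A section generates it if and only if it generates
$\omega^{[r]}_{(\bar X,\bar C+\bar B)}$. The pair $(X,B)$ is {\em wlc}, with index $r>0$, if $\omega^{[r]}_{(X,B)}$ is invertible and
$(\bar X,\bar C+\bar B)$ is lc.

\begin{defn}
We say that $X$ has {\em Galois conductor} if for each component $P$ of $C^n$, the components of $\bar C^n$ above $P$
are Galois covers of $P$, all isomorphic over $P$.
\end{defn}

This holds if $X$ is demi-normal, if the irreducible components of $X$ are normal, or if $X$ is an irreducible toric variety.
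It places no bound on the multiplicity of $X$ in codimension one.

\begin{prop}\label{sharp}
Let $(X,B)$ be a wlc pair with Galois conductor and even index $r$. There exist an slc pair $(X^\sharp,B^\sharp)$ and
a projective morphism $p\colon X^\sharp\to X$ with the following properties:
\begin{itemize}
\item[1)] $\omega^{[r]}_{(X^\sharp,B^\sharp)}\simeq p^*\omega^{[r]}_{(X,B)}$.
\item[2)] $p$ has a section, whose image is a union of lc centers.
\end{itemize}
\end{prop}

\begin{proof}
We insert a new component over each component of $C$, and we attach the branches of $X$ to it one at a time.

{\em Step 1: the glueing data.} For $l\ge 1$, let $y_1,\ldots,y_l$ be affine coordinates on $\bP^l$, with origin $o$.
Let $\Sigma_l$ be the toric boundary, and set $\theta_l=\wedge_i\, dy_i/y_i$. We identify each hyperplane
$H_i=(y_i=0)\subset \bP^{l+1}$ with $\bP^l$, by omitting the coordinate $y_i$. Then $\Res_{H_i}\theta_{l+1}=\pm\theta_l$.

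For each component $P$ of $C^n$, choose a component $R_P$ of $\bar C^n$ above it. Let $G_P$ be its Galois group over $P$, and let $B_P$ be
the different of $(\bar X,\bar C+\bar B)$ on $R_P$. For each component $Q$ of $\bar C^n$ above $P$, choose a $P$-isomorphism
$\iota_Q\colon Q\to R_P$. Fix $l$ so large that for each $P$ we can choose pairwise distinct indices in $\{1,\ldots,l+1\}$ as follows: one
index $i(Q)$ for each $Q$ above $P$, and two indices $i(\gamma),i'(\gamma)$ for each $\gamma\in G_P$. Define a normal lc pair of pure dimension by
$$
(T,\Theta)=\big((\bar X,\bar C+\bar B)\times (\bP^l,\Sigma_l)\big)\ \sqcup\ \bigsqcup_P \big((R_P,B_P)\times (\bP^{l+1},\Sigma_{l+1})\big).
$$
Let $D\le \lfloor\Theta\rfloor$ be the sum of $\bar C\times \bP^l$ and of the divisors $R_P\times H_i$, where $i$ runs over the indices
chosen for $P$. Let $\tau$ be the involution of the normalization $D^n$ which exchanges its components in pairs, by the isomorphisms
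$$
\iota_Q\times 1\colon Q\times \bP^l\to R_P\times H_{i(Q)},\qquad
\gamma\times 1\colon R_P\times H_{i(\gamma)}\to R_P\times H_{i'(\gamma)}.
$$

{\em Step 2: the quotient.} Let $\Pi$ be the quotient of $\bP^{l+1}$ by the permutations of $y_1,\ldots,y_{l+1}$.
Viewing $\bP^l$ as $H_{l+1}$, we obtain a finite morphism $q\colon T\to X\times \Pi$, whose restriction to $D^n$ is $\tau$-invariant.
Let $\cA\subset q_*\cO_T$ be the coherent subalgebra of functions whose restriction to $D^n$ is $\tau$-invariant.
Set $X^\sharp=\Spec_{X\times \Pi}\cA$, and let $p$ be the projection to $X$.

The algebra $\cA$ contains the ideal of $D$, so $T\to X^\sharp$ is an isomorphism outside $D$. At the generic points of $D$, it glues the
components in pairs by $\tau$, which produces nodes. The quotient $q_*\cO_T/\cA$ embeds in the direct image of $\cO_{D^n}$, by the
$\cA$-linear map $h\mapsto h|_{D^n}-\tau^*(h|_{D^n})$. So its associated points have codimension one, and $X^\sharp$ is $S_2$.
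Thus $X^\sharp$ is demi-normal, with normalization $T$ and conductor $D$. Let $B^\sharp$ be the image of $\Theta-D$.

{\em Step 3: pluricanonical forms.} Let $\omega$ generate $\omega^{[r]}_{(X,B)}$ on an open subset of $X$, with residue $g^*\eta$.
Define a form $\omega^\sharp$ on the preimage of this open subset in $T$. It equals $\omega\otimes \theta_l^{\otimes r}$ on $\bar X\times \bP^l$, and
$(g^*\eta)|_{R_P}\otimes \theta_{l+1}^{\otimes r}$ on $R_P\times \bP^{l+1}$. This form generates $\omega^{[r]}_{(T,\Theta)}$.
Since $r$ is even, its residue on each component of $D^n$ above $P$ is the pullback of $\eta\otimes \theta_l^{\otimes r}$ from $P\times \bP^l$.
So the residue is $\tau$-invariant, and $\omega^\sharp$ generates $\omega^{[r]}_{(X^\sharp,B^\sharp)}$.
The map $\omega\mapsto \omega^\sharp$ is $\cO_X$-linear, so it gives 1). Since $(T,\Theta)$ is lc, $(X^\sharp,B^\sharp)$ is slc.

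{\em Step 4: the section.} Let $h$ be a local section of $\cA$. Denote by $\bar h$ its restriction to $\bar X\times o$, and by $h_P$ its restriction to
$R_P\times o$. By $\tau$-invariance, $h_P$ is $G_P$-invariant and $\bar h|_Q=\iota_Q^*h_P$. Hence $\bar h|_{\bar C^n}$ is pulled back from $C^n$,
that is $\bar h\in \cO_X$. The homomorphism $h\mapsto \bar h$ defines a section of $p$.
Its image is the image of $\bar X\times o$, which is a union of lc centers of $(T,\Theta)$.
\end{proof}

\begin{thm}\label{wlc}
Let $(X,B)$ be a wlc pair with Galois conductor and even index $r$. Then $X$ is a union of lc centers of a normal lc pair
$(Y,\Theta)$ with index $r$, which has simple normal crossings at the generic points of $X$. The iterated Poincar\'e residues at
these points extend to an isomorphism
$$
\Res^{[r]}_{Y\to X}\colon \omega^{[r]}_{(Y,\Theta)}|_X\isoto \omega^{[r]}_{(X,B)}.
$$
\end{thm}

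\begin{proof}
Embed $X$ in $X^\sharp$ by the section of Proposition~\ref{sharp}. Let $(Y,\Theta=X^\sharp+\Delta)$ be the thickening of
$(X^\sharp,B^\sharp)$ given by Theorem~\ref{main}. Then $X$ is a union of lc centers of $(Y,\Theta)$, and
$$
\omega^{[r]}_{(Y,\Theta)}|_X\simeq \omega^{[r]}_{(X^\sharp,B^\sharp)}|_X\simeq \omega^{[r]}_{(X,B)}.
$$
At a generic point of $X$, the Cartier divisor $X^\sharp$ is smooth, and the components of $\Delta$ cut out on it the
divisors $(y_i=0)$. So $(Y,\Theta)$ has simple normal crossings there. The isomorphism is the residue onto $X^\sharp$,
followed by the map $\omega\otimes\theta_l^{\otimes r}\mapsto \omega$.
\end{proof}

\begin{cor}\label{ab}
Let $(X,B)$ be a projective wlc pair with Galois conductor and even index $r$.
If $K_{\bar X}+\bar C+\bar B$ is semiample, so is $\omega^{[r]}_{(X,B)}$.
\end{cor}

\begin{proof}
On each component of $T$, the morphism to $X$ factors through $\bar X$. So $K_T+\Theta$ is semiample.
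For projective slc pairs, semiampleness of the log canonical divisor descends from the normalization~\cite[Theorem 1.4]{FG14}.
Hence $p^*\omega^{[r]}_{(X,B)}$ is semiample. Now restrict to the section.
\end{proof}

The Galois hypothesis cannot be removed. The next example is a global form of the obstruction called $\Q$-orientability in~\cite{Amb17}.

\begin{exmp}\label{cex}
Let $\bar X$ be the toric surface ${\mathbb F}_1$, with fiber coordinate $x$ and base coordinate $y$. Let $Q_1,Q_2$ be the invariant sections, of
self-intersection $1$ and $-1$, and let $\bar B$ be the sum of the two invariant fibers. Define $g\colon Q_1\sqcup Q_2\to \bP^1$ by
$z=y^2$ on $Q_1$, and by $z=y$ on $Q_2$. Let $X$ be obtained by pinching $\bar X$ along $g$, and let $B$ be the image of $\bar B$.
The surface $X$ is weakly normal and $S_2$. It is projective, since the ample line bundle $\cO(2Q_1-Q_2)$ restricts to $g^*\cO(1)$,
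and therefore descends to $X$.

Let $r>0$ be even, and set $\theta=\frac{dx}{x}\wedge \frac{dy}{y}$. The form $g^*(dz/z)$ equals $2\,dy/y$ on $Q_1$, and $dy/y$ on $Q_2$.
So $\omega^{[r]}_{(X,B)}$ consists of the forms $f\theta^{\otimes r}$, where $f$ is regular on $\bar X$ and
$$
f|_{Q_1}=2^r g^*h,\qquad f|_{Q_2}=g^*h
$$
for some function $h$ on $\bP^1$. This is the line bundle obtained by patching trivial bundles with the constants $2^r$ and $1$.
Thus $(X,B)$ is wlc, and $\omega^{[r]}_{(X,B)}$ is trivial on $\bar X$. But it has no non-zero global section, for any even $r>0$.
So Corollary~\ref{ab} fails.

The conclusion of Theorem~\ref{wlc} fails too. Otherwise, Theorem~\ref{union} gives $f\colon (X',B')\to X$, where $(X',B')$ is a projective slc
pair with $K_{X'}+B'$ numerically trivial. This divisor is torsion, by~\cite{Gon13}. Since $f_*\cO_{X'}=\cO_X$, the line bundle
$\omega^{[r]}_{(X,B)}$ is also torsion, a contradiction.
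\end{exmp}

\begin{question}
Is every wlc pair, \'etale locally, a union of lc centers of a normal lc pair?
\end{question}


\end{document}
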